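\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\Ex}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\reg}{\mathrm{reg}}
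\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Noise as the Boolean algebra of factors\\ of a reversible Markov process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider all the ways of splitting an ergodic reversible Markov process into two independent processes. Any two splittings have a common refinement, unless some function of the process is a Gaussian process or a Brownian motion on the circle. Apart from these two exceptions, the direct factors therefore form a noise-type Boolean algebra. This is a de Rham theorem with no assumption of smoothness, dimension, transition density or spectral gap. The algebra is classical in the presence of a gap, and it is black for the scaling limit of dynamical percolation.
\end{abstract}

\section*{Introduction}

A probability space splits into two independent parts in many ways, and two splittings are usually unrelated. The theory of noises deals with families of splittings that do have common refinements. Tsirelson \cite{Ts} axiomatized these families as noise-type Boolean algebras, and answered a question of J.~Feldman \cite{Fe} by proving that the complete ones are classical. One of his aims was to obtain a single noise of percolation \cite{SS}, instead of one noise for each class of planar domains. In that theory the Boolean algebra is still a datum, to be supplied together with the probability space.

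Elsewhere in mathematics such an algebra is not supplied but found. A Riemannian manifold determines its own decomposition into a product, apart from a Euclidean factor (de Rham \cite{dR}). A finite connected graph does so without exceptions (Sabidussi \cite{Sa}, Vizing \cite{Vi}). A random vector determines its linear decomposition into independent coordinates, apart from the Gaussian ones (Darmois \cite{Da}). These theorems rest on curvature, on combinatorics or on a linear structure. A black noise comes with none of these. It may, however, carry a natural reversible dynamics, as the noise of percolation does \cite{GPS2}.

The present article shows that a reversible dynamics is enough. For an arbitrary ergodic symmetric Markov semigroup there are just two obstructions to the compatibility of direct factors. Gaussian variables are the only obstruction to their commutativity, and Brownian motions on the circle are the only further obstruction. In their absence, the set of \emph{all} direct factors is a noise-type Boolean algebra. Thus the axioms of \cite{Ts} become a theorem about Markov processes, and nonclassical noises enter the decomposition theory of such processes.

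The proof uses the first-order calculus of Cipriani and Sauvageot \cite{CS}, which is available for every Dirichlet form. There is no second-order calculus in this generality, hence no connection and no curvature. They are replaced by two arguments: a high-energy limit along the Schr\"odinger group (Section~\ref{s3}), and a comparison of two ways of exchanging parts between two independent copies of the process (Section~\ref{s4}).

\section{Main results}

\subsection{Definitions}

Let $(\Om,\F,P)$ be a standard probability space and $H=L_2(\Om,\F,P)$. Hilbert spaces are real, and are complexified when needed. As in \cite{Ts}, $\La$ is the lattice of sub-$\sigma$-fields modulo null sets. For $x\in\La$, $H_x$ is the subspace of $x$-measurable functions and $Q_x$ is the projection onto it.

A \emph{noise-type Boolean algebra} is a distributive sublattice $B\subset\La$, containing $0_\La$ and $1_\La$, in which every $x$ has a complement $x'$ independent of $x$. Its first chaos consists of all $f$ such that $f=Q_xf+Q_{x'}f$ for every $x\in B$. The algebra is \emph{classical} if the first chaos generates $\F$, and \emph{black} if the first chaos is $\{0\}$ while $0_\La\ne1_\La$.

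Throughout, a \emph{process} is a strongly continuous semigroup $T_t=e^{-tL}$ of self-adjoint positivity preserving operators on $H$ such that $\ker L$ is the space of constants. We write $(X_t)_{t\in\R}$ for the corresponding stationary Markov process; it is reversible and ergodic. Only its finite-dimensional distributions are used.

\begin{definition}
A $\sigma$-field $x\in\La$ is a \emph{factor} of the process if there is $x'\in\La$, independent of $x$, such that $x\vee x'=1_\La$, the spaces $H_x$ and $H_{x'}$ are invariant under all $T_t$, and
\[
T_t(fg)=(T_tf)(T_tg)\qquad\text{for } f\in H_x,\ g\in H_{x'}.
\]
\end{definition}

Equivalently, $\Om=\Om_x\times\Om_{x'}$ and the two coordinates of $X$ are independent processes. Each of them is again a process in our sense. The complement $x'$ is unique (Fact~\ref{product}).

\begin{definition}
Factors $x,y$ are \emph{compatible} if
\[
(x\wedge y)\vee(x\wedge y')\vee(x'\wedge y)\vee(x'\wedge y')=1_\La .
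\]
A factor is \emph{central} if it is compatible with every factor. The set of all central factors is the \emph{center} of the process.
\end{definition}

\begin{definition}
(a) A \emph{Gaussian variable} is a nonconstant $f\in H$ such that the random variables $(T_sf)(X_t)$, for $s\ge0$ and $t\in\R$, are jointly Gaussian.

(b) A \emph{circular variable} is a measurable $\chi:\Om\to\mathbb C$ such that $|\chi|=1$ and, for some $c>0$,
\[
T_t\chi^n=e^{-cn^2t}\chi^n\qquad\text{for all } n\in\mathbb Z,\ t\ge0 .
\]
In this case $\chi(X_t)$ is a Brownian motion on the circle.

(c) A \emph{flat variable} is a Gaussian or a circular one. A factor $x$ \emph{has} such a variable if there is an $x$-measurable one.
\end{definition}

\subsection{The simplest incompatible factors}

Let $X$ be the standard Ornstein--Uhlenbeck process in $\R^2$. Every line through the origin gives a factor. For two lines that are neither equal nor perpendicular, the four meets are trivial, and $Q_xQ_y\ne Q_yQ_x$.

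Now let $\Om$ be the compact group dual to the discrete group $\mathbb Q^2$, with its Haar measure and its characters $\chi_\ga$, $\ga\in\mathbb Q^2$. Put $T_t\chi_\ga=e^{-t|\ga|^2}\chi_\ga$. This is the Brownian motion along the dense image of $\R^2$ in $\Om$. Every rational line gives a factor. These factors commute, but the factor of an axis is not compatible with the factor of a diagonal.

The second process has circular variables and no Gaussian ones. Indeed, for a Gaussian variable $f$, the function $T_1f$ would be smooth on almost every orbit of $\R^2$. Its gradient would have a constant nonzero length, since its quadratic variation is deterministic. Such a function on $\R^2$ is affine, which stationarity forbids.

\subsection{On compatibility}

Nothing else can go wrong.

\begin{theorem}\label{main}
Let $x,y$ be factors of a process.

\textup{(a)} If $x$ has no Gaussian variable, then $Q_xQ_y=Q_yQ_x$.

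\textup{(b)} If $x$ has no flat variable, then $x$ and $y$ are compatible.
\end{theorem}

No assumption is made on $x'$, $y$ or $y'$.

\begin{theorem}\label{boolean}
The center of a process is a noise-type Boolean algebra, and it contains every factor that has no flat variable. In particular, if the process has no flat variable, then the set of all its factors is a noise-type Boolean algebra.
\end{theorem}

A factor $x\ne0_\La$ is \emph{indecomposable} if the process on $\Om_x$ has no factors other than $0_\La$ and $x$. The process is the \emph{product} of a finite or countable family of factors $x_i$ if the corresponding coordinates of $X$ are independent and $\sup_ix_i=1_\La$.

\begin{corollary}\label{unique}
Let a process be a product of indecomposable factors, at most one of which has a flat variable. Then every representation of the process as a product of indecomposable factors consists of the same $\sigma$-fields.
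\end{corollary}

Thus independent reversible sources of this kind are determined by their mixture under an arbitrary measurable bijection, up to their order and a recoding of each source.

\subsection{On classicality and blackness}

\begin{theorem}\label{gap}
If $L$ has a spectral gap, then the center is complete and classical. If in addition there is no flat variable, then the process is, in a unique way, the product of at most countably many indecomposable factors and one factor \textup(possibly trivial\textup) that contains no indecomposable factor.
\end{theorem}

Without a gap the picture changes. Say that an event $A$ has \emph{finite perimeter} if
\[
\mathbb P(X_0\in A,\ X_t\notin A)=O(t)\qquad\text{as } t\to0+ .
\]

\begin{proposition}\label{perimeter}
If the events of finite perimeter generate $\F$, then there is no flat variable.
\end{proposition}

This applies to every process with a bounded generator. It also applies to every ergodic reversible spin system with bounded flip rates, critical or not.

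\begin{example}
Let $\mu$ be a probability measure of full support on the Cantor set. The clopen subsets $A$ form a countable group under symmetric difference. Let $\Om$ be the dual group, with characters $\chi_A$, and put $T_t\chi_A=e^{-t\mu(A)}\chi_A$. That is, at rate $1/2$ a point is chosen according to $\mu$, and all $\chi_A$ with $A$ containing this point change sign.

The generator is bounded, so the factors form a noise-type Boolean algebra. It contains the $\sigma$-fields $\sigma(\chi_C:C\subset A)$. Every nonempty clopen set splits into two nonempty ones, so the first chaos is $\{0\}$. The algebra is black.
\end{example}

\begin{example}
Let $X$ be the scaling limit of dynamical percolation on the triangular lattice. We use the following known properties.
\begin{itemize}
\item $X$ is a reversible Markov process on the quad-crossing space, whose invariant law is the scaling limit of critical percolation \cite{GPS2}. It is ergodic \cite{GPS1,HMP}.
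\item Its restrictions to disjoint open sets are independent, as they are on the lattice.
\item The crossing event of a polygonal quad has finite perimeter. Indeed, the clock rate times the expected number of pivotal sites stays bounded as the mesh tends to zero \cite{GPS1,GPS2}. These events generate $\F$.
\item The $\sigma$-fields of the domains in the algebra generated by rectangles form a black noise \cite{SS}.
\end{itemize}
By the second and the fourth property, these $\sigma$-fields are factors. By Proposition~\ref{perimeter} and Theorem~\ref{boolean}, all factors of $X$ form a noise-type Boolean algebra. It contains the noise of percolation and is therefore black. Its definition mentions no domains, nor even the plane.
\end{example}

\begin{question}
Is this algebra equal to the noise-type completion (\cite{Ts}, Definition 1.8) of the noise of percolation?
\end{question}

\subsection{On available decomposition theorems}

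De Rham's uniqueness theorem was extended to complete manifolds that are not simply connected by Eschenburg and Heintze \cite{EH}, and to finite-dimensional geodesic spaces by Foertsch and Lytchak \cite{FL}. For the Hilbert factor of a metric space see \cite{FLS}. Evans and Molchanov \cite{EM} proved unique factorization of metric measure spaces when distances are added. These results start from a metric. For the Brownian motion on a closed simply connected manifold, and for the random walk on a finite connected graph, there is no flat variable, and Corollary~\ref{unique} gives back the classical uniqueness statements.

In statistics the subject of Corollary~\ref{unique} is known as nonlinear independent component analysis. Hyv\"arinen and Morioka \cite{HM}, and Schell and Oberhauser \cite{SO}, prove identifiability of finitely many real-valued sources under smooth mixing, given nondegeneracy conditions on smooth two-time densities. Their sources need not be Markov or reversible. Ours must be, but the state spaces and the mixing are merely measurable. For the Darmois theorem on compact abelian groups, the setting of our second example, see \cite{GF}.

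We do not classify the factors that lie outside the center.

\section{Preliminaries}

\subsection{Partial energies}

Let $\E(F,G)=\ip{L^{1/2}F}{L^{1/2}G}$ be the Dirichlet form, $\E(F)=\E(F,F)$, and let $\D$ be its domain with the form norm. The algebra $\A=\D\cap L_\infty$ is dense in $\D$.

Let $u$ be a factor. We write $u(\om)\in\Om_u$ for the corresponding coordinate of $\om$, and $\D_u,\A_u$ for the objects of the process on $\Om_u$. A factor of that process is a factor of the whole process. On $H=H_u\otimes H_{u'}$ we put $L^u=(L|_{H_u})\otimes I$, and denote its form by $\E^u$. Then $\E=\E^u+\E^{u'}$ and $\ker L^u=H_{u'}$. Since $L^u$ commutes with $L$, the space $\D$ is a form core for $L^u$, and for $F,G\in\D$
\begin{equation}\label{conserved}
\E^u(T_sF,G)=\E^u(F,T_sG),\qquad \E^u(e^{isL}F)=\E^u(F).
\end{equation}

Call a sequence in $\A$ \emph{tame} if it is bounded both in $L_\infty$ and in $\D$. The sign $\odot$ denotes the algebraic tensor product.

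\begin{fact}\label{dense}
The algebra $\A_u\odot\A_{u'}$ is dense in $\D$. Every $F\in\A$ is the $L_2$ limit of a tame sequence from this algebra.
\end{fact}

\begin{proof}
The first claim follows from the spectral theorem and truncation. For the second, let $F_n\to F$ in $\D$, with $F_n$ in the algebra. Take a bounded $C^1$ function $\theta$ with $|\theta'|\le1$ that is the identity on the range of $F$. Apply to $F_n$ a polynomial that is $1/n$-close to $\theta$ in $C^1$ on an interval containing the range of $F_n$.
\end{proof}

A symmetric form $\E^0$ on $\D$ \emph{splits across} $u$ if
\[
\E^0(hg,\tilde h\tilde g)=\E^0(h,\tilde h)\ip g{\tilde g}+\ip h{\tilde h}\E^0(g,\tilde g)
\qquad\text{for } h,\tilde h\in\D_u,\ g,\tilde g\in\D_{u'}.
\]
A \emph{$u$-slice} of $F\in\D$ is a function $F_g=\Ex(Fg\,|\,u)\in\D_u$, where $g\in H_{u'}$.

\begin{fact}\label{slices}
If $0\le\E^0\le\E$ and $\E^0$ splits across $u$, then $\E^0(F_g)\le\|g\|^2\E^0(F)$.
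\end{fact}

\begin{proof}
For a finite sum $F=\sum h_jg_j$ with orthonormal $g_j$ we have $\E^0(F)\ge\sum\E^0(h_j)$ and $F_g=\sum\ip{g_j}gh_j$. Use the Cauchy--Schwarz inequality and Fact~\ref{dense}.
\end{proof}

\subsection{The differential}

The following construction is that of \cite{CS}; see also \cite{HRT}. We recall it in a form that needs no topology on $\Om$.

Consider the ideal of all $\Phi=\sum F_j\otimes G_j\in\A\odot\A$ such that $\sum F_jG_j=0$. Since
\[
\Ex F(X_0)G(X_t)=\ip FG-t\,\E(F,G)+o(t),
\]
the limit of $t^{-1}\Ex\Phi(X_0,X_t)$ as $t\to0+$ exists for every $\Phi$ in this ideal. Let $\M$ be the Hilbert space obtained from the ideal and the seminorm
\[
\|\Phi\|^2=\lim_{t\to0+}\frac1{2t}\,\Ex\,\Phi(X_0,X_t)^2 .
\]
Multiplications by $F\otimes1$ and by $1\otimes F$ give commuting self-adjoint operators $F_l$ and $F_r$ on $\M$, of norm at most $\|F\|_\infty$. We call them the two \emph{actions} of $\A$, and abbreviate $F_l\xi$ to $F\xi$.

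Put $\partial F=1\otimes F-F\otimes1$. Then $\|\partial F\|^2=\E(F)$, so $\partial$ extends to a closed operator with domain $\D$. The vectors $G\,\partial F$, for $F,G\in\A$, are total in $\M$, and
\begin{equation}\label{leibniz}
\partial(FG)=F_l\,\partial G+G_r\,\partial F,\qquad (G_r-G_l)\,\partial F=(F_r-F_l)\,\partial G .
\end{equation}
For $F=(F_1,\dots,F_k)\in\A^k$ and $\theta\in C^1(\R^k)$ we have the chain rule
\begin{equation}\label{chain}
\partial\,\theta(F)=\sum_j\theta_j(F_l,F_r)\,\partial F_j,\qquad
\theta_j(s,t)=\int_0^1\frac{\partial\theta}{\partial s_j}\bigl(\tau s+(1-\tau)t\bigr)\,d\tau .
\end{equation}
It is an algebraic identity for polynomials, and it extends by approximation.

\begin{fact}\label{continuity}
If a tame sequence $F_n$ converges to $F\in\A$ in $L_2$, then both actions of $F_n$ converge strongly to those of $F$. In particular, $\M$ is separable.
\end{fact}

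\begin{proof}
We may assume $F=0$. For $G\in\A$,
\[
\|(F_n)_l\,\partial G\|^2=\|(F_n)_r\,\partial G\|^2=\E(G,GF_n^2)-\tfrac12\E(G^2,F_n^2).
\]
Both $GF_n^2$ and $F_n^2$ tend to $0$ weakly in $\D$. The last claim follows from the separability of $\D$.
\end{proof}

\begin{fact}\label{product}
For a factor $u$,
\[
\M=(\M_u\otimes H_{u'})\oplus(H_u\otimes\M_{u'}),\qquad
\partial(hg)=\partial h\otimes g+h\otimes\partial g
\]
for $h\in\D_u$, $g\in\D_{u'}$. On the first summand $\A_u$ has its two actions on $\M_u$. On the second, both actions of $\A_u$ are the multiplication on $H_u$. The projection $p_u$ onto the first summand commutes with both actions of $\A$, and
\[
\E^u(F,G)=\ip{p_u\partial F}{\partial G}.
\]
The complement $u'$ is determined by $u$.
\end{fact}

\begin{proof}
Let $\Phi,\Psi$ belong to the ideals of $u,u'$ respectively, and let $h\in\A_u$, $g\in\A_{u'}$. By independence of the two processes, $\|g\Phi\|=\|g\|\,\|\Phi\|$. Also $(g_r-g_l)\Phi=0$ and $\ip{g\Phi}{h\Psi}=0$, because the expectations involved are products of two terms of order $O(t)$. Hence the direct sum embeds isometrically into $\M$, with the stated actions.

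By Facts \ref{dense} and \ref{continuity}, both summands are invariant under the actions of $\A$, and their sum contains $\partial\D$. So it is the whole of $\M$.

The first summand is the closed span of $\A\,\partial\A_u$, so it depends on $u$ only. Finally, $\D_{u'}$ is the kernel of $p_u\partial$.
\end{proof}

We identify $\M_u$ with $\M_u\otimes1\subset\M$.

\subsection{The regular part}

A vector $\xi\in\M$ is \emph{local} if $F_l\xi=F_r\xi$ for all $F\in\A$. It is \emph{regular} if, in addition, there is $\rho\in L_1$ such that $\ip{F\xi}\xi=\Ex(F\rho)$ for all $F\in\A$. Both properties are preserved by every bounded operator that intertwines the actions.

Local vectors form a closed invariant subspace. Let $\partial^cF$ be the projection of $\partial F$ onto it. The second identity in \eqref{leibniz} shows that the projection of $\partial F$ onto $\ker(F_r-F_l)$ is local. Hence, for $F\in\A$,
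\begin{equation}\label{localpart}
\partial^cF\ \text{ is the projection of }\ \partial F\ \text{ onto }\ \ker(F_r-F_l).
\end{equation}

The local subspace carries a representation of the commutative $C^*$-algebra generated by $\A$. The regular vectors form the part of this representation that is absolutely continuous with respect to $P$. They therefore form a closed invariant subspace, on which the action extends normally to $L_\infty$. So this subspace is a direct integral,
\[
\M^\reg=\int^\oplus M_\om\,P(d\om).
\]
We write $\ip\cdot\cdot_\om$ for the inner product of $M_\om$, and $\nabla F$ for the regular part of $\partial F$. The gradient $\nabla$ obeys the usual Leibniz rule. Since the vectors $G\,\partial F$ are total,
\begin{equation}\label{span}
\text{if }\xi\in\M^\reg\text{ and }\ip{\nabla F}\xi_\om=0\text{ a.e. for every }F\in\D,\text{ then }\xi=0 .
\end{equation}

\begin{fact}\label{chain2}
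Let $F_1,\dots,F_k\in\D$ have regular differentials, and let $\theta\in C^1(\R^k)$ have bounded derivatives. Then $\partial\,\theta(F)=\sum_j\frac{\partial\theta}{\partial s_j}(F)\,\partial F_j$.
\end{fact}

\begin{proof}
Apply \eqref{chain} to the truncations of the $F_j$, which converge to $F_j$ in $\D$. Use dominated convergence and the closedness of $\partial$.
\end{proof}

\begin{fact}\label{fibers}
For a factor $u$,
\[
\M^\reg=(\M_u^\reg\otimes H_{u'})\oplus(H_u\otimes\M_{u'}^\reg).
\]
Moreover, a vector of $\M_u\otimes H_{u'}$ is regular as soon as it satisfies the definition of regularity for all $F\in\A_u$.
\end{fact}

\begin{proof}
The components of such a vector along an orthonormal basis of $H_{u'}$ are regular in $\M_u$. So the vector lies in $\M_u^\reg\otimes H_{u'}$. Conversely, a vector of this space satisfies the definition for $F\in\A_u\odot\A_{u'}$, and then for all $F\in\A$ by Facts \ref{dense} and \ref{continuity}.
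\end{proof}

Thus
\[
M_\om=M^u_{u(\om)}\oplus M^{u'}_{u'(\om)},
\]
where $M^u$ is the field of Hilbert spaces of the process on $\Om_u$. On $\M^\reg$ the projection $p_u$ acts fiber by fiber. The embedding of $M^u$ into $M$ sends the gradient of $h\in\D_u$ to the gradient of the same function on $\Om$. Hence these embeddings are consistent when one passes to a factor of a factor.

\subsection{Two projections}

Let $p,q$ be orthogonal projections on a Hilbert space $\V$, and put $p'=I-p$, $q'=I-q$. They are in \emph{generic position} \cite{Ha} if each of $p\V,p'\V$ meets each of $q\V,q'\V$ only at $0$.

In general, $\Theta=(p-q)^2$ commutes with $p$ and $q$. It equals $I-qpq$ on $q\V$ and $q'pq'$ on $q'\V$, and similarly with $p,q$ exchanged. The two projections commute on $\ker\Theta\oplus\ker(I-\Theta)$, and they are in generic position on its orthogonal complement.

Call a bounded bilinear form $N$ on $\V$ \emph{diagonal} if $N(p\al,\be)=N(\al,p\be)$ and $N(q\al,\be)=N(\al,q\be)$ for all $\al,\be$.

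\begin{fact}\label{diagonal}
Let $p,q$ be in generic position. A diagonal form that vanishes on $p\V\times p\V$, or on $p'\V\times p'\V$, is zero.
\end{fact}

\begin{proof}
In the first case the operator of the form commutes with $p,q$ and vanishes on $p\V$. The orthogonal complement of its kernel is a $q$-invariant subspace of $p'\V$, hence $\{0\}$. The second case is symmetric.
\end{proof}

\section{The diagonal blocks}\label{s3}

Throughout Sections \ref{s3}--\ref{s6}, $x$ and $y$ are factors of a process, $p=p_x$ and $q=p_y$.

\begin{lemma}\label{singular}
The projections $p,q$ commute on the orthogonal complement of $\M^\reg$.
\end{lemma}

\begin{proof}
Every $\xi\in q'\M=H_y\otimes\M_{y'}$ satisfies the definition of regularity for $F\in\A_y$. Then so does $qp\xi$, since $qp$ commutes with the actions. By Fact~\ref{fibers}, $qp\xi$ is regular. Thus the range of $qpq'$ lies in $\M^\reg$. This subspace reduces $p$ and $q$, so $qpq'=0$ on its complement.
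\end{proof}

The operator $qpq$ on $\M_y\otimes H_{y'}$ commutes with multiplication by $\A_{y'}$, and hence by $L_\infty(\Om_{y'})$. So it is given by a measurable family of operators
\[
k(\eta):\M_y\to\M_y,\qquad 0\le k(\eta)\le I,\qquad \eta\in\Om_{y'}.
\]
For each $h\in\A_y$, almost every $k(\eta)$ commutes with the actions of $h$.

\begin{lemma}\label{high}
Let $h_n$ be complex functions, bounded in $\D_y$, with $\|h_n\|\to0$. Assume that the functions $b_n(\eta)=\ip{k(\eta)\partial h_n}{\partial h_n}$ converge to $b$ in the weak$^*$ topology of $L_\infty(\Om_{y'})$. Then $b$ is constant.
\end{lemma}

\begin{proof}
Fix $s\in\R$ and define $b_{n,s}$ in the same way from $e^{isL}h_n$. These functions are real and uniformly bounded. Passing to a subsequence, we may assume that they have a weak$^*$ limit $b_s$.

Let $g\in\D_{y'}$ be complex. In $\partial(h_ng)=\partial h_n\otimes g+h_n\otimes\partial g$ the second term tends to $0$. Hence $\E^x(h_ng)\to\Ex(b|g|^2)$. In the same way,
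\[
\E^x\bigl(e^{isL}(h_ng)\bigr)\to\Ex\bigl(b_s|e^{isL}g|^2\bigr).
\]
By \eqref{conserved} the two limits are equal. We polarize this equality and take one of the two functions to be $1$. This gives $\Ex(bg)=\Ex(b_s\,e^{isL}g)$ for all $g$, that is, $e^{-isL}b=b_s$.

Since $b$ and $b_s$ are real, $\sin(sL)b=0$. This holds for every $s$, so $b\in\ker L$.
\end{proof}

\begin{proposition}\label{block}
The operator induced by $p_yp_xp_y$ on the fiber $M^y_{y(\om)}$ depends, almost everywhere, only on $y(\om)$.
\end{proposition}

\begin{proof}
Take real $h,\varphi\in\A_y$ and put $h_n=n^{-1}he^{in\varphi}$. By \eqref{leibniz} and \eqref{chain},
\[
\partial h_n=h\,m_n(\varphi_l,\varphi_r)\,\partial\varphi+o(1),\qquad
m_n(s,t)=\frac{e^{ins}-e^{int}}{n(s-t)} .
\]
Here $|m_n|\le1$, $m_n(s,s)=ie^{ins}$, and $m_n\to0$ off the diagonal. By \eqref{localpart},
\[
\partial h_n=ie^{in\varphi}h\,\partial^c\varphi+o(1).
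\]
Almost every $k(\eta)$ commutes with the unitary operators $e^{in\varphi_l}$. So Lemma~\ref{high} shows that $\ip{k(\eta)h\,\partial^c\varphi}{h\,\partial^c\varphi}$ does not depend on $\eta$.

Polarizing in $\varphi$ and in $h$, and using again the commutation with the action, we get the same for
\[
\ip{k(\eta)h\,\partial^c\varphi}{\tilde h\,\partial^c\tilde\varphi}.
\]
The vectors $h\,\partial^c\varphi$ are total in the local subspace of $\M_y$, which is separable and contains $\M_y^\reg$. Hence $qpq$ has the form $k\otimes I$ on $\M_y^\reg\otimes H_{y'}$.
\end{proof}

\section{Parallel differentials}\label{s4}

Proposition~\ref{block} holds for any two factors of any process. Applied to the product of two copies of our process, it yields the following result.

\begin{proposition}\label{parallel}
There is a closed subspace $\V\subset\M^\reg$ with the following properties.

\textup{(a)} $\V$ is invariant under $p$ and $q$, and they are in generic position on $\V$.

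\textup{(b)} $p_u\V\subset\M_u$ for each $u\in\{x,x',y,y'\}$.

\textup{(c)} For $\al,\be\in\V$, the function $\ip\al\be_\om$ is constant.

\textup{(d)} $p$ and $q$ commute on the orthogonal complement of the closed span $\G$ of $L_\infty\cdot\V$.
\end{proposition}

The proof is given after two lemmas.

On the fiber $M_\om$ consider $\Theta=(p-q)^2$. Let $G_\om$ be the orthogonal complement of $\ker\Theta\oplus\ker(I-\Theta)$, and put $G^u=G_\om\cap M^u$ for $u\in\{x,x',y,y'\}$. By Proposition~\ref{block}, the restriction of $\Theta$ to $M^u$ depends only on $u(\om)$. Hence so does $G^u$.

The three operators
\[
pq:G^y\to G^x,\qquad q'p':G^{x'}\to G^{y'},\qquad qpq':G^{y'}\to G^y
\]
are injective and have dense ranges. Their polar decompositions are
\begin{equation}\label{polar}
pq=A\,(I-\Theta)^{1/2},\qquad q'p'=B\,(I-\Theta)^{1/2},\qquad qpq'=C\,\bigl(\Theta(I-\Theta)\bigr)^{1/2},
\end{equation}
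where $A(\om),B(\om),C(\om)$ are unitary and intertwine the restrictions of $\Theta$.

The four spaces $G^u$ thus have a common dimension. It is measurable with respect to both $y$ and $y'$, so it is constant. Choosing a measurable orthonormal frame of $G^u$ over $\Om_u$, for each $u$, we identify all four with one Hilbert space $G$. Now $A,B,C$ are measurable functions on $\Om$ with values in the unitary operators on $G$. We write $C=C(\xi,\eta)$, where $\xi\in\Om_y$ and $\eta\in\Om_{y'}$.

\begin{lemma}\label{exchange}
For $(a,b)\in\Om\times\Om$, the product
\[
A(a)\,C\bigl(y(a),y'(b)\bigr)\,B(b)
\]
depends, almost everywhere, only on $x(a)$ and $x'(b)$.
\end{lemma}

\begin{proof}
Consider the process $T_t\otimes T_t$ on $\Om\times\Om$. Its fiber at $(a,b)$ is $M_a\oplus M_b$. The pair $(x(a),x'(b))$ generates a factor $w$, whose fiber is
\[
M^x_{x(a)}\oplus M^{x'}_{x'(b)}.
\]
The point $c=(y(a),y'(b))\in\Om$ generates another factor. This factor is a copy of the original process, and its fiber is
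\[
M_c=M^y_{y(a)}\oplus M^{y'}_{y'(b)}.
\]
Therefore $x(c)$ generates a factor $v$. The projection $p_v$ equals $p(c)$ on $M_c$ and vanishes on the orthogonal complement of $M_c$.

We compute the block of $p_v$ that leads from $M^{x'}_{x'(b)}$ to $M^x_{x(a)}$. A vector of the former space is projected into $M_c$ by $q'(b)$. Then $p(c)$ is applied. Only the component in $M^y_{y(a)}$ lies in $M_a$, and this component is projected by $p(a)$. So the block is
\[
(pq)(a)\,(qpq')(c)\,(q'p')(b).
\]
By Proposition~\ref{block}, applied to $p_wp_vp_w$, it depends only on $x(a)$ and $x'(b)$.

By \eqref{polar}, the restriction of this block to $G^{x'}$ is
\[
A(a)\,C(c)\,B(b)\,\Theta^{1/2}(I-\Theta)^{3/2}.
\]
The last operator depends only on $x'(b)$ and has a dense range, so it can be removed.
\end{proof}

\begin{lemma}\label{frames}
The four frames can be chosen so that $A=B=C=I$.
\end{lemma}

\begin{proof}
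Take $b,\tilde b\in\Om$, and put $\eta=y'(b)$, $\tilde\eta=y'(\tilde b)$. Multiply the product of Lemma~\ref{exchange} for $(a,\tilde b)$ on the left by the adjoint of the product for $(a,b)$. The term $A(a)$ cancels. Hence, for almost all $(\eta,\tilde\eta)$, the function
\[
a\mapsto C(y(a),\eta)^*\,C(y(a),\tilde\eta)
\]
is $x$-measurable.

Exchanging $x$ and $x'$ preserves the spaces $G^u$ and replaces $C$ by $-C$. So the same function is also $x'$-measurable. It is therefore constant.

Fixing a typical $\tilde\eta$ we get $C(\xi,\eta)=C_1(\xi)C_2(\eta)$ with unitary $C_1,C_2$. After a change of the frames of $G^y$ and $G^{y'}$ we have $C=I$.

Now $A(a)B(b)$ depends only on $x(a)$ and $x'(b)$. So $A$ is $x$-measurable and $B$ is $x'$-measurable. A change of the frames of $G^x$ and $G^{x'}$ makes them equal to $I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{parallel}]
In the frames of Lemma~\ref{frames} the four restrictions of $\Theta$ become one operator on $G$. It is measurable with respect to both $y$ and $y'$, hence constant. Thus on $G_\om=G^y\oplus G^{y'}=G\oplus G$ we have constant matrices
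\begin{equation}\label{matrices}
q=\begin{pmatrix}I&0\\0&0\end{pmatrix},\qquad
p=\begin{pmatrix}I-\Theta&R\\R&\Theta\end{pmatrix},\qquad R=\bigl(\Theta(I-\Theta)\bigr)^{1/2}.
\end{equation}

Let $\V=G\oplus G$ be the space of constant sections. Then (a) and (c) hold, and so does (b) for $y$ and $y'$.

For $e\in G$, the section $p(e,0)$ is equal to the constant $(I-\Theta)^{1/2}e$ in the frame of $G^x$, since $A=I$. So it belongs to $\M_x$. Such sections are dense in $p\V$, which gives (b) for $x$. The equality $B=I$ gives (b) for $x'$ in the same way.

Finally, $\G=\int^\oplus G_\om\,P(d\om)$, and (d) follows from Lemma~\ref{singular}.
\end{proof}

\section{The Gaussian case}\label{s5}

\begin{proposition}\label{gaussian}
If $\V$ is not orthogonal to $\partial\D$, then $x$ has a Gaussian variable.
\end{proposition}

\begin{proof}
Let $S:\V\to H$ be the restriction of the adjoint of the bounded operator $\partial T_1$. Since $T_1H$ is dense in $\D$, we have $S\ne0$.

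If $\al\in\M_u$, then $\ip{\partial F}\al=\ip{\partial Q_uF}\al$ for $F\in\D$, by Fact~\ref{product}. By Proposition~\ref{parallel}(b), $S$ therefore maps $p_u\V$ into the zero-mean part of $H_u$, for each of the four factors $u$. So the form $\ip{S\al}{S\be}$ is diagonal. By Fact~\ref{diagonal}, there is $\al_0\in p\V$ such that $f=S\al_0\ne0$. This $f$ is $x$-measurable and nonconstant.

The rest is a version of the argument of Darmois. Fix $s_1,\dots,s_n\ge0$ and $t_1,\dots,t_n\in\R$. Let $p,q$ act coordinatewise on $\V^n$; they remain in generic position. Put
\[
Z(\al)=\sum_j(T_{s_j}S\al_j)(X_{t_j})\qquad\text{for }\al\in\V^n .
\]
This is a bounded linear map into the square integrable random variables. The variables $Z(p\al)$ and $Z(p'\al)$ are independent, and so are $Z(q\al)$ and $Z(q'\al)$. Hence, on a small ball around $0$, the function $\psi(\al)=\log\Ex e^{iZ(\al)}$ satisfies
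\[
\psi(\al)=\psi(p\al)+\psi(p'\al)=\psi(q\al)+\psi(q'\al).
\]

Its second directional derivative at $\al$ is a bounded bilinear form $N_\al$, and the displayed identities show that $N_\al$ is diagonal. They also show that $N_\al-N_{p\al}$ vanishes on $p\V^n\times p\V^n$. By Fact~\ref{diagonal}, applied to the real and imaginary parts, $N_\al=N_{p\al}$. Likewise $N_\al=N_{p'\al}$. Combining the two, we get $N_\al=N_{p'p\al}=N_0$.

So $\psi$ is quadratic near $0$, and every $Z(\al)$ is Gaussian. Taking for the $\al_j$ multiples of $\al_0$, we see that $f$ is a Gaussian variable.
\end{proof}

\section{The divergence-free case; proving Theorem \ref{main}}\label{s6}

Until the end of the proof of Proposition~\ref{circular} we assume that $\V$ is orthogonal to $\partial\D$. The case $\V=\{0\}$ is included.

\subsection{Commutativity and compatibility}

For $\al\in\V$ and $F\in\D$ put $D_\al F=\ip{\nabla F}\al_\om$. By Proposition~\ref{parallel}(c), for an orthonormal basis $(\al_j)$ of $\V$,
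\begin{equation}\label{bessel}
\sum_j\|D_{\al_j}F\|^2\le\E(F).
\end{equation}
For $F,G\in\A$ we have $\Ex D_\al(FG)=\ip{\partial(FG)}\al=0$. By the Leibniz rule and density, $D_\al$ is skew-symmetric on $\D$. If $\al\in p_u\V$, then $D_\al$ acts only on the tensor factor $H_u$, by Proposition~\ref{parallel}(b).

In what follows $h,\tilde h\in\D_y$ and $g,\tilde g\in\D_{y'}$. Define antisymmetric $G$-valued forms $d,d'$ by
\[
\ip{d(h,\tilde h)}e=\ip{D_{(e,0)}h}{\tilde h},\qquad
\ip{d'(g,\tilde g)}e=\ip{D_{(0,e)}g}{\tilde g}\qquad\text{for } e\in G.
\]

\begin{lemma}\label{formula}
We have
\begin{equation}\label{energy}
\E^x(hg,\tilde h\tilde g)=\E^x(h,\tilde h)\ip g{\tilde g}+\ip h{\tilde h}\E^x(g,\tilde g)-2\ip{d(h,\tilde h)}{R\,d'(g,\tilde g)} .
\end{equation}
\end{lemma}

\begin{proof}
We decompose $p$ into four blocks with respect to $q$ and $q'$. The off-diagonal blocks vanish on the complement of $\G$, and on $\G$ they are given by \eqref{matrices}. They contribute
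\[
\ip{R\,d(h,\tilde h)}{d'(\tilde g,g)}+\ip{R\,d'(g,\tilde g)}{d(\tilde h,h)},
\]
which is the last term of \eqref{energy}.

The block $qpq$ contributes $\Ex\bigl(\kappa(h,\tilde h)g\tilde g\bigr)$, where
\[
\kappa(h,\tilde h)=\ip{k(\cdot)\partial h}{\partial\tilde h}\in L_\infty(\Om_{y'})
\]
is symmetric in $h,\tilde h$. For $\tilde g=1$ the other three blocks contribute nothing. So \eqref{conserved}, applied to $hg$ and $\tilde h$, gives
\[
\Ex\bigl(\kappa(T_sh,\tilde h)\,T_sg\bigr)=\Ex\bigl(\kappa(h,T_s\tilde h)\,g\bigr)
\]
for all $g$. That is, $T_s\,\kappa(T_sh,\tilde h)=\kappa(T_s\tilde h,h)$.

The same holds with $h$ and $\tilde h$ exchanged. Hence $\kappa(T_sh,\tilde h)$ is invariant under $T_{2s}$, and so it is constant. Letting $s\to0$ we see that $\kappa(h,\tilde h)$ is constant. Its value is $\E^x(h,\tilde h)$.

The block $q'pq'$ is treated in the same way.
\end{proof}

\begin{proposition}\label{commute}
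The projections $Q_x$ and $Q_y$ commute. If $\V=\{0\}$, then $x$ and $y$ are compatible.
\end{proposition}

\begin{proof}
By \eqref{energy} with $\tilde g=1$ and Fact~\ref{dense},
\[
\E^x(F,Q_yG)=\E^x(Q_yF,Q_yG)\qquad\text{for } F,G\in\D .
\]
The same holds for $\E^{x'}=\E-\E^x$, and also with $y'$ in place of $y$. Since $\D$ is a form core, $H_y$ and $H_{y'}$ reduce $L^x$ and $L^{x'}$. In particular $Q_y$ commutes with the projection onto $\ker L^{x'}=H_x$.

Let $\V=\{0\}$. Then \eqref{energy} says that
\[
L^x=(L^x|_{H_y})\otimes I+I\otimes(L^x|_{H_{y'}}),
\]
because $\D_y\odot\D_{y'}$ is a form core for both sides. Both summands are positive. Comparing the kernels, we get $H_{x'}=H_{x'\wedge y}\otimes H_{x'\wedge y'}$. Thus $x'=(x'\wedge y)\vee(x'\wedge y')$. The same argument for $L^{x'}$ gives $x=(x\wedge y)\vee(x\wedge y')$.
\end{proof}

\subsection{Momentum}

\begin{lemma}\label{symmetry}
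Every $D_\al$ commutes with every $T_s$ on $\D$.
\end{lemma}

\begin{proof}
Fix $s>0$. Each of the first two terms of \eqref{energy} satisfies the first identity in \eqref{conserved}. Hence so does the third:
\[
\ip{d(T_sh,\tilde h)}{R\,d'(T_sg,\tilde g)}=\ip{d(h,T_s\tilde h)}{R\,d'(g,T_s\tilde g)} .
\]
Take $\tilde h=h$, and put $e=R\,d(T_sh,h)$ and $D=D_{(0,e)}$. Since $d$ is antisymmetric, the identity becomes $DT_s=-T_sD$ on $\D_{y'}$.

So the bounded operator $DT_s$ on $H_{y'}$ anticommutes with $T_s$. It then commutes with $T_s^2$, and hence with the positive square root $T_s$. Therefore $DT_{2s}=0$, and by density $D=0$. By \eqref{span}, $e=0$.

Since $R$ is injective, $d(T_sh,h)=0$ for all $h$. Polarization gives $d(T_sh,\tilde h)=d(h,T_s\tilde h)$. This is the claim for $\al\in q\V$. The case $\al\in q'\V$ is symmetric.
\end{proof}

Thus each $D_\al$ restricts to a bounded skew-adjoint operator on every spectral subspace $H(\lambda)=\mathbf 1_{[0,\lambda]}(L)H$.

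\begin{lemma}
These restrictions commute with each other.
\end{lemma}

\begin{proof}
For $F,G\in H(\lambda)$ put $N(\al,\be)=\ip{[D_\al,D_\be]F}G$. Operators on different tensor factors commute, so $N$ is diagonal.

If $F\in H_{x'}$, then $N$ vanishes on $p\V\times p\V$, and so $N=0$ by Fact~\ref{diagonal}. For $\al,\be\in p'\V$ the commutator acts only on the tensor factor $H_{x'}$, and we have just seen that it vanishes there. So for arbitrary $F$ the form $N$ vanishes on $p'\V\times p'\V$. Apply Fact~\ref{diagonal} again.
\end{proof}

The commuting operators $-iD_{\al_j}$ have a joint spectral measure on the complexification of $H$. By \eqref{bessel} it is concentrated on square summable sequences. We therefore regard it as a projection-valued measure on $\V$, and call it the \emph{momentum}. It commutes with $L$, and $D_\al$ corresponds to the function $\ga\mapsto i\ip\al\ga$.

For each of the four factors $u$, the momentum on $H_u$ is concentrated on $p_u\V$. The momentum on $H=H_u\otimes H_{u'}$ is the product of those on $H_u$ and $H_{u'}$. In particular, the eigenspace $H^\ga$ of a point $\ga\in\V$ satisfies
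\begin{equation}\label{eigen}
H^\ga=H_u^{p_u\ga}\otimes H_{u'}^{p_{u'}\ga}.
\end{equation}

\begin{lemma}\label{atoms}
If $\V\ne\{0\}$, then there are $\ga\in p'\V$ and $\varphi\in\D_{x'}\cap H^\ga$, both nonzero.
\end{lemma}

\begin{proof}
Let $\mu$ and $\mu'$ be finite measures of the maximal spectral types of the momentum on $H_y$ and $H_{y'}$. The spectral measure of every vector of $H$ is absolutely continuous with respect to $\mu\times\mu'$ on $q\V\times q'\V$.

For a vector of $H_{x'}$ this measure is concentrated on $p'\V$. By generic position, $p'\V$ meets each translate of $q\V$, and each translate of $q'\V$, in at most one point. By Fubini's theorem, the continuous parts of $\mu$ and $\mu'$ contribute nothing to the restriction of $\mu\times\mu'$ to $p'\V$. So this restriction is purely atomic, and $H_{x'}$ is spanned by eigenvectors.

We have $p'\V\ne\{0\}$. By \eqref{span}, not all the eigenvalues are $0$. Applying $T_1$ to an eigenvector with a nonzero eigenvalue, we get one that lies in $\D_{x'}$.
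\end{proof}

\subsection{Finishing the proof}

\begin{proposition}\label{circular}
If $\V\ne\{0\}$, then $x$ has a circular variable.
\end{proposition}

\begin{proof}
Let $J$ be the projection of $\M$ onto the orthogonal complement of $\G$. It commutes with $p$ and $q$. For $F\in\D\cap H^\delta$ we have $(I-J)\partial F=iF\delta$. So we look for an eigenvector that is annihilated by $J\partial$. Put
\[
\E^0(F)=\|Jp\,\partial F\|^2=\E^x(F)-\|(I-J)p\,\partial F\|^2 .
\]

The form $\E^0$ splits across $x$, because $G^x$ depends only on $x(\om)$.

It also splits across $y$. Indeed, the matrices \eqref{matrices} are constant. So the form $\|(I-J)p\,\partial F\|^2$ satisfies a formula like \eqref{energy}, with the same last term, and this term cancels in $\E^0$.

Take $\varphi$ and $\ga$ from Lemma~\ref{atoms}. Then $p\,\partial\varphi=0$, so $\E^0(\varphi)=0$. Let $\psi$ be a nonzero $y$-slice of $\varphi$, and let $\chi$ be a nonzero $x$-slice of $\psi$. By Fact~\ref{slices}, $\E^0(\chi)=0$. By \eqref{eigen}, $\chi\in H^\delta$ with $\delta=pq\ga$. By generic position, $\delta\ne0$.

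Since $\chi$ is $x$-measurable, $p'\partial\chi=0$. Hence $J\partial\chi=0$, that is,
\[
\partial\chi=i\chi\,\delta .
\]
By Fact~\ref{chain2}, the function $(1+|\chi|^2)^{-1}$ has zero differential. So $|\chi|$ is constant, and we may assume that $|\chi|=1$.

Then $\partial\chi^n=in\chi^n\delta$ for all $n\in\mathbb Z$. For real $F\in\D$, with $\E$ extended bilinearly,
\[
\E(\chi^n,F)=in\,\Ex(\chi^nD_\delta F)=-in\,\Ex(F\,D_\delta\chi^n)=n^2\|\delta\|^2\,\Ex(\chi^nF).
\]
Thus $L\chi^n=n^2\|\delta\|^2\chi^n$, and $\chi$ is a circular variable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $x$ has no Gaussian variable, then $\V$ is orthogonal to $\partial\D$ by Proposition~\ref{gaussian}. Proposition~\ref{commute} gives (a). If $x$ has no circular variable either, then $\V=\{0\}$ by Proposition~\ref{circular}, and Proposition~\ref{commute} gives (b).
\end{proof}

\section{The center}

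\subsection{The Boolean algebra; proving Theorem \ref{boolean} and Corollary \ref{unique}}

For a factor $y$ put $\La_{y,y'}=\{u\vee v:u\le y,\ v\le y'\}$. We use Theorem 3.8 of \cite{Ts}: this set is a sublattice of $\La$, and $(u,v)\mapsto u\vee v$ is a lattice isomorphism onto it, whose inverse is $z\mapsto(z\wedge y,z\wedge y')$. In particular, $x$ and $y$ are compatible if and only if $x,x'\in\La_{y,y'}$.

\begin{proof}[Proof of Theorem~\ref{boolean}]
Let $x_1,x_2$ be central. Their four meets are independent and generate $\F$. The corresponding subspaces are invariant under $T_t$, and $T_t$ is multiplicative on products of four functions, one from each subspace. Hence $x_1\wedge x_2$ is a factor, with complement $x_1'\vee x_2'$.

For every factor $y$, both of these $\sigma$-fields lie in the sublattice $\La_{y,y'}$. So $x_1\wedge x_2$ is central. The center contains $0_\La$ and $1_\La$ and is closed under complements, so it is a complemented sublattice.

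For central $x$, every factor lies in $\La_{x,x'}$, where $z\mapsto x\wedge z$ is a lattice homomorphism. This is the distributive law. The remaining assertions follow from Theorem~\ref{main}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{unique}]
Let $(x_i)$ be the given family and $(y_j)$ another one. Let $x=x_i$ have no flat variable. Then $y_j=(y_j\wedge x)\vee(y_j\wedge x')$ for all $j$, so
\[
1_\La=\Bigl(\sup_j\,(y_j\wedge x)\Bigr)\vee\Bigl(\sup_j\,(y_j\wedge x')\Bigr).
\]
It follows that $x=\sup_j(y_j\wedge x)$, and so some $y_j\wedge x$ is nontrivial. It is a factor both of the process on $\Om_x$ and of the process on $\Om_{y_j}$. Hence $x=y_j$.

If no $x_i$ has a flat variable, the $y_j$ found in this way generate $\F$, and there are no others. Otherwise let $x_0$ be the exceptional factor. By uniqueness of the complement, the remaining $y_j$ generate $x_0$. Since $x_0$ is indecomposable, there is only one of them.
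\end{proof}

\subsection{The spectral gap; proving Theorem \ref{gap}}

Let $B$ be a noise-type Boolean algebra. For a finite Boolean subalgebra $b\subset B$ put
\[
K_b=\sum_a(I-Q_{a'}),
\]
the sum being over the atoms $a$ of $b$. These commuting operators increase with $b$. They are functions on the spectral space of $B$; let $K$ be their supremum. We use two results of \cite{Ts}. By Theorem 7.7 there, $B$ is classical if and only if $K<\infty$ almost everywhere. By Theorem 1.5 there, in this case $(\sup_nx_n)\vee(\inf_nx_n')=1_\La$ for every increasing sequence in $B$.

\begin{proof}[Proof of Theorem~\ref{gap}]
Let $B$ be the center and $\lambda>0$ the gap. For every factor $a$ we have $L^a\ge\lambda(I-Q_{a'})$. Summing over the atoms of $b$ we get
\[
\lambda\ip{K_bF}F\le\E(F)\qquad\text{for } F\in\D.
\]
So $K$ is integrable with respect to the spectral measure of every $F\in\D$. Since $\D$ is dense, $K<\infty$ almost everywhere, and $B$ is classical.

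Let $x_n\in B$ increase, and put $x=\sup_nx_n$, $z=\inf_nx_n'$. Then $x$ and $z$ are independent and generate $\F$. The spaces $H_x$ and $H_z$ are invariant. The identity $T_t(fg)=(T_tf)(T_tg)$ holds for $f\in H_{x_n}$ and $g\in H_z$, and so for all $f\in H_x$. Thus $x$ is a factor, and $x'=z$.

For every factor $y$ the set $\La_{y,y'}$ is closed under monotone limits (\cite{Ts}, Theorem 3.8). So $x$ and $z$ are central. By separability of $H$, every supremum or infimum in $\La$ is attained on a countable subfamily. Hence $B$ is complete.

If there is no flat variable, the indecomposable factors are exactly the atoms of $B$. There are at most countably many of them. They, together with the complement of their supremum, form the required decomposition. In any decomposition of the stated kind, an atom that is not listed would be contained in the last factor. So all atoms are listed, which gives uniqueness.
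\end{proof}

\subsection{Finite perimeter; proving Proposition \ref{perimeter}}

\begin{proof}[Proof of Proposition~\ref{perimeter}]
Suppose that there is a flat variable. Let $f$ be this variable if it is circular, and its image under $T_1$ if it is Gaussian. Then $f$ belongs to the domain of $L$, and $Lf\ne0$. Writing $\Delta F=F(X_t)-F(X_0)$, we have in both cases $\Ex|\Delta f|^4=O(t^2)$.

Let $A$ have finite perimeter. By H\"older's inequality,
\[
2\,\bigl|\Ex\bigl(\mathbf 1_A\,(f-T_tf)\bigr)\bigr|=|\Ex(\Delta\mathbf 1_A\,\Delta f)|
\le\bigl(\Ex|\Delta\mathbf 1_A|\bigr)^{3/4}\bigl(\Ex|\Delta f|^4\bigr)^{1/4}=O(t^{5/4}).
\]
Hence $\Ex(\mathbf 1_A\,Lf)=0$. The events of finite perimeter form an algebra that generates $\F$. So $Lf=0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} Cipriani, F. and Sauvageot, J.-L. (2003). Derivations as square roots of Dirichlet forms. \emph{J. Funct. Anal.} \textbf{201} 78--120.

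\bibitem{Da} Darmois, G. (1953). Analyse g\'en\'erale des liaisons stochastiques. \emph{Rev. Inst. Internat. Statist.} \textbf{21} 2--8.

\bibitem{dR} de Rham, G. (1952). Sur la r\'eductibilit\'e d'un espace de Riemann. \emph{Comment. Math. Helv.} \textbf{26} 328--344.

\bibitem{EH} Eschenburg, J.-H. and Heintze, E. (1998). Unique decomposition of Riemannian manifolds. \emph{Proc. Amer. Math. Soc.} \textbf{126} 3075--3078.

\bibitem{EM} Evans, S. N. and Molchanov, I. The semigroup of metric measure spaces and its infinitely divisible probability measures. arXiv:1401.7052.

\bibitem{GF} Feldman, G. M. (2008). \emph{Functional Equations and Characterization Problems on Locally Compact Abelian Groups}. European Mathematical Society, Z\"urich.

\bibitem{Fe} Feldman, J. (1971). Decomposable processes and continuous products of probability spaces. \emph{J. Funct. Anal.} \textbf{8} 1--51.

\bibitem{FL} Foertsch, T. and Lytchak, A. (2008). The de Rham decomposition theorem for metric spaces. \emph{Geom. Funct. Anal.} \textbf{18} 120--143.

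\bibitem{FLS} Foertsch, T., Lytchak, A. and Soultanis, E. Hilbert space factor of metric spaces. arXiv:2503.00864.

\bibitem{GPS1} Garban, C., Pete, G. and Schramm, O. (2010). The Fourier spectrum of critical percolation. \emph{Acta Math.} \textbf{205} 19--104.

\bibitem{GPS2} Garban, C., Pete, G. and Schramm, O. (2018). The scaling limits of near-critical and dynamical percolation. \emph{J. Eur. Math. Soc.} \textbf{20} 1195--1268. arXiv:1305.5526.

\bibitem{Ha} Halmos, P. R. (1969). Two subspaces. \emph{Trans. Amer. Math. Soc.} \textbf{144} 381--389.

\bibitem{HMP} Hammond, A., Mossel, E. and Pete, G. Exit time tails from pairwise decorrelation in hidden Markov chains, with applications to dynamical percolation. arXiv:1111.6618.

\bibitem{HRT} Hinz, M., R\"ockner, M. and Teplyaev, A. Vector analysis for Dirichlet forms and quasilinear PDE and SPDE on metric measure spaces. arXiv:1202.0743.

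\bibitem{HM} Hyv\"arinen, A. and Morioka, H. (2017). Nonlinear ICA of temporally dependent stationary sources. In \emph{Proceedings of AISTATS 2017}.

\bibitem{Sa} Sabidussi, G. (1960). Graph multiplication. \emph{Math. Z.} \textbf{72} 446--457.

\bibitem{SO} Schell, A. and Oberhauser, H. Nonlinear independent component analysis for discrete-time and continuous-time signals. arXiv:2102.02876.

\bibitem{SS} Schramm, O. and Smirnov, S. (2011). On the scaling limits of planar percolation. With an appendix by C.~Garban. \emph{Ann. Probab.} \textbf{39} 1768--1814.

\bibitem{Ts} Tsirelson, B. (2014). Noise as a Boolean algebra of $\sigma$-fields. \emph{Ann. Probab.} \textbf{42} 311--353.

\bibitem{Vi} Vizing, V. G. (1963). The Cartesian product of graphs. \emph{Vychisl. Sistemy} \textbf{9} 30--43.

\end{thebibliography}

\end{document}
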